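\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Definition}[Theorem]{\sc Definition}
\newtheorem{Remark}[Theorem]{\sc Remark}

\def\C{{\mathbb{C}}}
\def\L{{\mathbb{L}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\F{{\mathbb{F}}}
\def\A{{\mathbb{A}}}
\def\P{{\mathbb{P}}}
\def\Gm{{\mathbb{G}_m}}
\def\E{{\mathcal{E}}}
\def\K{{\mathcal{K}}}
\def\Om{{\Omega^*}}
\def\pf{{\noindent{\sc Proof: }}}
\newcommand\ra{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\hocolim}{hocolim}

\begin{document}

\title{Cobordism of Classifying Spaces of Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide, for every simple algebraic group $G$ over $\C$ and every odd prime $p$, whether the map $\Om(BG)\ra MU^*(BG)$ is an isomorphism at $p$. It fails to be one exactly for $SL(n)/\mu_m$ with $p\mid m$ and $p^2\mid n$, and for $E_8$ and the adjoint group of type $E_6$ at $p=3$. In these cases we show that $MU^*(BG)$ has nonzero elements of odd degree. Totaro's conjecture on the Chow ring of $BG$ follows for all simple groups at all odd primes. For $PGL(n)$ with $n\not\equiv 8 \pmod{16}$, we show that the map is an isomorphism integrally if and only if no square greater than $4$ divides $n$.
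\end{abstract}

\maketitle

\section{Introduction}

The algebraic cobordism $\Om(X)$ of Levine and Morel \cite{LM} maps to the complex cobordism $MU^*(X)$ of a smooth complex variety $X$. Deshpande \cite{Des} extended this map to the classifying space of a linear algebraic group $G$. He proved that it is an isomorphism for $GL(n)$, $SL(n)$, $Sp(n)$, $O(n)$, $SO(2n+1)$, finite abelian groups and the quaternion group. Yagita \cite{Yag} studied the same question for Brown--Peterson theory. The aim of this paper is to find out how far the isomorphism extends among simple groups, of any isogeny type.

Let $R$ be $\Z$ or $\Z_{(p)}$. We always introduce coefficients before taking inverse limits. Consider the following three conditions on $G$.
\begin{enumerate}
\item[(A)] The map $\phi:\Om(BG;R)\ra MU^*(BG;R)$ is an isomorphism of topological rings.
\item[(B)] Totaro's cycle map $CH^*(BG)\otimes R\ra MU^*(BG;R)\,\widehat\otimes_{MU^*}\Z$ is an isomorphism.
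\item[(C)] $MU^*(BG;R)$ is zero in odd degrees.
\end{enumerate}
It is formal that (A) implies (B) and that (B) implies (C). Totaro \cite{To1} conjectured that (C) implies (B). Kono and Yagita \cite{KoY} conjectured that (C) always holds.

We show that for $G$ simple, $p$ odd and $R=\Z_{(p)}$ the three conditions are equivalent, and that they fail exactly in the cases
\begin{align}\label{list}
SL(n)/\mu_m \text{ with } p\mid m,\ p^2\mid n; \qquad E_6^{ad} \text{ with } p=3; \qquad E_8 \text{ with } p=3
\end{align}
[Theorem \ref{main}]. In particular Totaro's conjecture holds for simple groups at odd primes. By the values of the torsion index in \cite{To2}, the cases (\ref{list}) are those in which $p^2$ divides the torsion index of $G$. We also treat $PGL(n)$ at the prime $2$. For $n\not\equiv 8\pmod{16}$ we get
\[ \Om(BPGL(n))\cong MU^*(BPGL(n)) \iff \text{no square greater than $4$ divides $n$} \]
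[Theorem \ref{pgl}]. We do not settle $n\equiv 8\pmod{16}$ at the prime $2$, nor Totaro's conjecture for arbitrary groups.

Condition (C) was proved for $PGL(p)$, and for the simply connected exceptional groups at odd primes outside (\ref{list}), by Kono and Yagita \cite{KoY} and by Kameko and Yagita \cite{KaY}. Vistoli \cite{Vis} described the Chow ring of $BPGL(p)$, and Gu \cite{Gu} studied the Brown--Peterson cohomology of $BPGL(n)$ in low degrees. In the other direction, Kriz \cite{Kriz} found a finite group with odd Morava $K$-theory.

The main point of the paper is the construction of odd classes in all the cases (\ref{list}). We reduce to a finite group $\Gamma$. A relation in $H_2(\Gamma)$ between commuting pairs gives a closed $3$-manifold with a $\Gamma$-action, mapping to a flag variety. We prove that its cobordism class is nonzero when the pairs can be separated in a suitable sense [Theorem \ref{odd}]. For the positive cases we use stratifications, in the manner of Totaro's work on mixed Tate classifying spaces \cite{To3}.

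The paper is organized as follows. Section 2 collects the topological tools. Section 3 gives a criterion for (A), and section 4 verifies it in the positive cases. Section 5 constructs odd classes for finite groups. Section 6 applies this to the quotients of $SL(n)$. Section 7 deals with the two exceptional cases and completes the classification.

\section{Preliminaries on Cobordism}

All varieties and groups are over $\C$. Varieties are quasi-projective and actions are linearized. We write $X_{hG}$ for the Borel construction, and $h_G^*(X)=h^*(X_{hG})$ for a cohomology theory $h$. The Lazard ring is $\L=\Om=MU^*$. Coefficients in $R$ are often left out of the notation. For a fixed prime $p$, we call $G$ \emph{even} if (C) holds with $R=\Z_{(p)}$.

\subsection{Inverse Limits}

Choose an embedding $G\subset GL(N)$, and let $St_j$ be the variety of surjections $\C^j\ra\C^N$. For a $G$-variety $X$ put $X_j=(X\times St_j)/G$. In each degree we define
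\[ \Om(BG;R)=\varprojlim_j\, \Om(St_j/G)\otimes R .\]
For $R=\Z$ this agrees with the definition in \cite{Des}; see \cite{Kri}. For smooth $X$ the maps $\Om(X_{j+1})\ra\Om(X_j)$ are onto, by localization and homotopy invariance.

Call a space $X$ with finite skeleta $X^k$ \emph{regular} if the image of $MU^*(X)$ spans $H^*(X;\Q)$. In that case the image of $MU^i(X)$ in $MU^i(X^k)$ has finite index in the image of $MU^i(X^{k+1})$. So the tower is Mittag-Leffler and $MU^*(X;R)=\varprojlim MU^*(X^k)\otimes R$. By Landweber \cite{La1}, every $BG$ is regular, and the images in $MU^*(BG^k)$ stabilize in all degrees at once; see also \cite[Lemma 2.2]{To1}.

The target of (B) is the limit over $k$ of these stable images tensored over $MU^*$ with $\Z$. It depends only on the topological module $MU^*(BG;R)$. Since $\Om(X)\otimes_\L\Z=CH^*(X)$, condition (A) implies (B). The stable images are finitely presented over $MU^*\otimes R$, so (B) implies (C) by Nakayama's lemma. We also see that (C) holds for $\Z$ if and only if it holds for every $\Z_{(p)}$.

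\subsection{Euler Classes}

We write $[w](t)$ for the $w$-series of the formal group law. The next lemma is a cobordism form of the Atiyah--Bott lemma; compare \cite{PT}.

\begin{Lemma}\label{AB}
Suppose that $X_{hG}$ is regular, and that a central cocharacter $\Gm\ra G$ acts trivially on $X$. Let $V$ be an equivariant vector bundle on which it has no zero weight. Then the Euler class $e(V)$ is not a zero divisor in $MU_G^*(X;R)$.
\end{Lemma}

\pf We may assume that $X_{hG}$ is connected. The cocharacter gives a map $m:B\Gm\times X_{hG}\ra X_{hG}$ which is the identity on the second factor. Let $B$ be a finite skeleton of $X_{hG}$. In $MU^*(B)[[t]]$, the class $m^*e(V)$ is the sum of $\prod_i[w_i](t)$ and a nilpotent element, where the $w_i$ are the weights.

By Landweber's filtration theorem \cite{La2}, $MU^*(B)$ has a finite filtration with quotients of the form $MU^*$ or $MU^*/(\ell,v_1,\dots,v_k)$, with $\ell$ prime. These rings are domains over which each $[w_i](t)$ is nonzero. So $\prod_i[w_i](t)$ is not a zero divisor, and neither is $m^*e(V)$. If $e(V)u=0$, it follows that $u|_B=0$ for every $B$. Hence $u=0$. \qed

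\subsection{Centralizers}

\begin{Lemma}\label{cent}
If a reductive group is even, then so is the centralizer of any finite abelian $p$-subgroup.
\end{Lemma}

\pf We use the method of the localization theorem. By induction we may assume that the subgroup $A$ is cyclic, of order $q>1$. Pass to a compact form $K\subset U(N)$, with $A$ inside the diagonal torus $T$. Let $C$ and $Z$ be the centralizers of $A$ in $K$ and in $U(N)$, and put $M=U(N)/K$. The space $M_{hT}$ is a flag bundle over $BK$, so $MU_T^{odd}(M)=0$.

The pair $(M,M^A)$ has finitely many equivariant cells, with isotropy groups not containing $A$. Hence $MU_T^*(M,M^A)$ is killed by a product $e=c_1(\chi_1)\cdots c_1(\chi_k)$, where each character $\chi_i$ of $T$ is nontrivial on $A$. Therefore $e$ kills $MU_T^{odd}(M^A)$. One component of $M^A$ is $Z/C$, and $X=(Z/C)_{hT}\simeq (T\backslash Z)_{hC}$ is an iterated projective bundle over $BC$. It is enough to show that $MU^{odd}(X)=0$.

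Suppose not. Then the image $I$ of $MU^{odd}(X)$ over some finite skeleton of $BC$ is a nonzero finitely presented $MU^*_{(p)}$-module. For large $\nu$, all entries of negative degree in a presentation of $I$ vanish in $K(\nu)^*=\F_p[v_\nu^{\pm1}]$. So $I\otimes K(\nu)^*\neq0$. The augmentation ideal $\mathfrak a$ of $MU^{even}(X)$ acts nilpotently on $I$. Thus there are a graded $MU^*$-linear map $\ell:MU^{odd}(X)\ra K(\nu)^*$ killing $\mathfrak a\cdot MU^{odd}(X)$, and a class $u$ with $\ell(u)\ne0$.

The group $A$ is central in $C$ and acts trivially on $T\backslash Z$. This gives a map $m:BA\times X\ra X$. By Lemma \ref{AB} and the Gysin sequence, $MU^*(BA\times X)=MU^*(X)[[t]]/[q](t)$. Applying $\ell$ to the relation $m^*(e)m^*(u)=0$, we get
\[ \prod_{i=1}^k[w_i](t)\cdot(\ell(u)+\text{higher terms})\in [q](t)\,K(\nu)^*[[t]], \]
where $q\nmid w_i$. The left side has order at most $k(q/p)^\nu$ in $t$, and $[q](t)$ has order $q^\nu$. This is a contradiction once $p^\nu>k$. \qed

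\subsection{Morava Theories}

Let $\E_\nu$ be Morava $E$-theory of height $\nu\geq 2$ with residue field $\overline\F_p$. Let $\K$ be its quotient by the maximal ideal. It is an $\E_\nu$-module, and as a spectrum it is a wedge of suspensions of $K(\nu)$.

For a finite group $\Gamma$, the $K(\nu)$-local norm map from homotopy orbits to homotopy fixed points is an equivalence \cite{GS, HS}. The resulting isomorphism $\K_0(B\Gamma)\cong\K^0(B\Gamma)$ takes the class of a point to the transfer of $1$. So
\begin{align}\label{tr} \mathrm{tr}_1^\Gamma(1)\neq0 \text{ in } \K^0(B\Gamma). \end{align}

\begin{Lemma}\label{morava}
(a) If a finite group $\Gamma$ is even, then $\E_\nu^{odd}(B\Gamma)=0$.

(b) Let a finite group $H$ act on a finite abelian $p$-group $A$, with character group $\widehat A$. Then $\E_2^*(B(A\rtimes H))\cong\E_2^*(B(\widehat A\rtimes H))$ as graded groups.
\end{Lemma}

\pf (a) By Landweber exactness, $\E_\nu^*(B)=\E_\nu^*\otimes_{MU^*}MU^*(B)$ for finite complexes $B$. So the tower $\E_\nu^*(B\Gamma^k)$ is Mittag-Leffler and its odd part is pro-zero.

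(b) Write $\E_2[X]=L_{K(2)}(\E_2\wedge X_+)$. Hopkins and Lurie construct an equivalence $\E_2[BA]\simeq\E_2^{B\widehat A}$, natural in $A$ (\cite[Corollary 5.3.26]{HL}, applied to $\Sigma A$; see also \cite{BCSY}). Taking homotopy fixed points under $H$ and using the norm equivalence twice gives
\[ \E_2^{B(\widehat A\rtimes H)}\simeq\E_2[BA]^{hH}\simeq\E_2[B(A\rtimes H)]\simeq\E_2^{B(A\rtimes H)}. \]
\qed

\section{Tate Stacks}

Fix a prime $p$. For a smooth variety $X$, let $M(X)$ be the motivic $MGL_{(p)}$-module $MGL_{(p)}\wedge X_+$. The following is the cobordism version of a definition in \cite{To3}.

\begin{Definition}
For a smooth $G$-variety $X$, the stack $[X/G]$ is \emph{Tate} (at $p$) if $\hocolim_j M(X_j)$ lies in the localizing subcategory generated by the modules $\Sigma^{a,b}MGL_{(p)}$.
\end{Definition}

This depends only on the stack, by the usual double fibration argument. The Gysin triangle, homotopy invariance and the projective bundle formula give the following rules.
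\begin{itemize}
\item If $Z\subset X$ is smooth, closed and invariant, and two of $[Z/G]$, $[X/G]$, $[(X-Z)/G]$ are Tate, then so is the third.
\item An affine bundle, or the projective bundle of a nonzero vector bundle, is Tate if and only if its base is.
\item Products of Tate stacks are Tate, and so are $\Gm$-torsors over Tate stacks. In particular $BD$ is Tate for $D$ diagonalizable.
\item If $V$ is a representation and $G$ has finitely many orbits on $\P(V)$, with $BG_x$ Tate for every stabilizer $G_x$, then $BG$ is Tate. We call this the \emph{orbit rule}.
\end{itemize}
The bundle $\Surj(W,V)$ of surjections between two vector bundles on a Tate stack is also Tate. Indeed, over the flag bundle of $V$ it is a tower in which each step is an affine bundle with an affine subbundle removed.

\begin{Lemma}\label{retract}
(a) If $N\subset G$ is a closed subgroup, $p\nmid\chi(G/N)$ and $BN$ is Tate, then $BG$ is Tate.

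(b) If $G$ is connected and reductive and $p$ is not a torsion prime of $G$, then $BG$ is Tate.

(c) Suppose that $[(X\times U)/G]$ is Tate for invariant open subsets $U$ of representations, with complements of arbitrarily large codimension. Then $[X/G]$ is Tate.
\end{Lemma}

\pf The modules $M(X_j)$ are compact. So $[X/G]$ is Tate if and only if, for each $j$, some map $M(X_j)\ra M(X_{j'})$ vanishes in the Verdier quotient by the localizing subcategory above. It is therefore enough to find, for each $j$, an equivariant map $X'\ra X$ such that $[X'/G]$ is Tate and $M(X'_j)\ra M(X_j)$ has a section.

In (a) take $X'=G/N$. It has an equivariant compactification with normal crossing boundary, so $X'_j$ is dualizable over $St_j/G$. Hence there is a motivic Becker--Gottlieb transfer \cite{Le2}. Its composite with the projection is multiplication by an element of $\Omega^0(St_j/G)$ which restricts to $\chi(G/N)$ at a point. This element is a $p$-local unit.

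In (b) take $X'=G/B$. Some polynomial in the first Chern classes of equivariant line bundles has degree prime to $p$ on $G/B$ \cite{Dem}. Multiplying by it and pushing forward gives the section, up to a unit.

In (c) choose an affine bundle $J\ra X_j$ with $J$ affine, by Jouanolou's trick. If the codimension exceeds $\dim J$, a general section of the associated vector bundle on $J$ lands in $(X\times U)_j$. \qed

\medskip
Part (a) allows us to replace any group by a Levi factor. We now relate the Tate property to condition (A). The surjectivity in the next lemma is Kirwan's theorem \cite{Kir} for cobordism; see also \cite{PT}.

\begin{Lemma}\label{kirwan}
Let a connected reductive group $L$ act on a smooth projective variety $Y$ with a linearized ample line bundle. Then $Y_{hL}$ and $Y^{ss}_{hL}$ are regular, and $MU_L^*(Y)\ra MU_L^*(Y^{ss})$ is onto. Its kernel is spanned by push-forwards along equivariant maps $Z\ra Y$, where $Z$ is smooth and projective with image in $Y-Y^{ss}$.
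\end{Lemma}

\pf Let $T$ be a maximal torus. By the Bia{\l}ynicki-Birula decomposition, $H_T^*(Y;\Q)$ is spanned by the images of $H^*(Y^T\times BT;\Q)$ under equivariant algebraic correspondences. It pushes forward onto $H_L^*(Y;\Q)$. These maps also exist in cobordism, so $Y_{hL}$ is regular. So is $Y^{ss}_{hL}$, by Kirwan's rational surjectivity theorem.

The unstable locus has a stratification by smooth subvarieties $S_\beta$, which can be added to $Y^{ss}$ one at a time so that each union is open \cite[\S\S12--13]{Kir}. Each $S_\beta$ is a bundle of affine spaces over $L\times_{P_\beta}Z_\beta^{ss}$. Here $P_\beta$ is a parabolic subgroup, and $Z_\beta^{ss}$ is a semistable locus for the action of its Levi subgroup $L_\beta$ on a smooth projective subvariety $Z_\beta$. A central cocharacter of $L_\beta$ fixes $Z_\beta$ and has no zero weight on the normal bundle of $S_\beta$. By Lemma \ref{AB}, every Gysin sequence of the stratification is short exact. This proves surjectivity.

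Apply this surjectivity to $Z_\beta$. It shows that every class on $S_\beta$ comes from $L\times_{P_\beta}Z_\beta$. Choose a smooth projective equivariant compactification $Z$ of $S_\beta$ which maps both to $Y$ and to $L\times_{P_\beta}Z_\beta$. Every class on $S_\beta$ extends to $Z$. On an open set in which $S_\beta$ is closed, the push-forward of the extension is the Gysin image of the class. The description of the kernel follows by induction on the strata. \qed

\begin{Theorem}\label{compare}
Let $G$ be reductive. If $BG$ is Tate at $p$, then (A) holds for $R=\Z_{(p)}$. If $BG$ is Tate at every prime, then (A) holds for $R=\Z$.
\end{Theorem}

\pf The variety $U_j=St_j/G$ is a bundle of surjections over $BG$, so it is Tate. For every smooth $Z$ we then have, with coefficients in $R$,
\begin{align}\label{kunneth} \Om(U_j)\otimes_\L\Om(Z)\cong\Om(U_j\times Z). \end{align}
This is checked one prime at a time, as for Chow groups in \cite{To3}. There is a K\"unneth spectral sequence \cite[Proposition 7.7]{DI} from $\mathrm{Tor}^{MGL^{*,*}}(MGL^{*,*}(U_j),MGL^{*,*}(Z))$ to $MGL^{*,*}(U_j\times Z)$. On smooth varieties $MGL^{a,b}$ vanishes for $a>2b$, and $MGL^{2*,*}=\Om$ \cite{Le1}. So on the line $a=2b$ only the tensor product contributes, and no differential reaches it.

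Put $L=GL(N)$. The variety $L/G$ is affine. Embed it as a closed orbit in a representation, take the projective closure, and resolve equivariantly. We obtain a smooth projective $L$-variety $Y\supset L/G$ whose boundary is the support of an effective invariant ample divisor $D$. An invariant section of $\mathcal O(kD)$ is an invariant rational function, hence a constant. So $Y^{ss}=L/G$. The variety $Y_j=(Y\times St_j)/L$ is a smooth projective compactification of $U_j$.

By (\ref{kunneth}), the graph of the inclusion $U_j\subset Y_j$ has a class $\sum_i a_i\otimes b_i$ in $\Om(U_j)\otimes_\L\Om(Y_j)$. Define
\[ \theta_j:MU^*(Y_j)\ra\Om(U_j),\qquad \theta_j(y)=\sum_i a_i\int_{Y_j}\phi(b_i)\,y . \]
Both $\phi\theta_j$ and $\theta_j\phi$ are the restriction to $U_j$. The graph of $U_{j+1}\subset Y_{j+1}$ restricts on $U_j\times Y_{j+1}$ to the push-forward of the graph of $U_j\subset Y_j$. So the $\theta_j$ are compatible, and they define a continuous map $\theta:MU_L^*(Y)\ra\Om(BG)$.

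Let $f:Z\ra Y_j$ be a map from a smooth projective variety which misses $U_j$. Then $\sum a_i\otimes f^*b_i=0$ by (\ref{kunneth}), and so $\theta_jf_*=0$. By Lemma \ref{kirwan}, $\theta$ descends to a map $\bar\theta:MU^*(BG)\ra\Om(BG)$ with $\phi\bar\theta=1$. In each degree, $MU_L^*(Y)\ra MU^*(BG)$ is a continuous surjection of Polish groups, hence open. So $\bar\theta$ is continuous. Finally $\bar\theta\phi$ is the identity on the image of $\varprojlim\Om(Y_j)$, which is dense in $\Om(BG)$. Thus $\bar\theta$ is a continuous inverse of $\phi$. \qed

\section{Groups with Tate Classifying Space}

\begin{Lemma}\label{monomial}
Let $G$ have a diagonalizable subgroup $D$ of index at most $2$. Let $G$ act on the variety $S=(\Gm)^k$, $k\geq0$, with $D$ acting by translations. Then $[S/G]$ is Tate.
\end{Lemma}

\pf First suppose that $G=\Z/2$ and $D=1$. A $\Z[\Z/2]$-lattice is a sum of trivial, sign and regular lattices. So, after rescaling coordinates, the involution is a product of maps $z\mapsto\pm z$, $z\mapsto z^{-1}$ and $(z,w)\mapsto(w,z)$. Thus $S$ is the open torus in a product of copies of $\A^1$, $\P^1$ and $\A^2$ with linear actions. The other coordinate strata are tori of smaller dimension, and we conclude by induction.

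In general, let $V$ be a large multiple of a faithful representation induced from $D$. The open set on which $D$ acts freely is a union of coordinate tori $O$, and its complement has large codimension. If $G_O$ is the stabilizer of $O$, then $[(S\times O)/G_O]$ is the quotient of the torus $(S\times O)/D$ by a group of order at most $2$. Now apply Lemma \ref{retract}(c). \qed

\begin{Lemma}\label{easy}
The classifying spaces of $O(n)$, $SO(n)$ and $PGL(p)$ are Tate at $p$. So is that of the subgroup $T\rtimes\Z/p\subset PGL(p)$ generated by the diagonal torus and a cyclic permutation.
\end{Lemma}

\pf The orthogonal groups with $n\leq2$ are covered by Lemma \ref{monomial}. For $n\geq3$, the group $O(n)$ has two orbits on $\P^{n-1}$, whose stabilizers have Levi factors $O(n-1)\times\mu_2$ and $O(n-2)\times\Gm$. For $SO(n)$ these are $O(n-1)$ and $SO(n-2)\times\Gm$. Use the orbit rule and induction.

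Let $T\rtimes\Z/p$ act on the span $V$ of the matrix units $e_{i,i+1}$, $i\in\Z/p$. Its orbits on $\P(V)$ are unions of coordinate strata. The open orbit has stabilizer $\mu_p\times\Z/p$, and the other stabilizers lie in $T$. So the orbit rule applies. The quotient of $PGL(p)$ by this subgroup has Euler characteristic $(p-1)!$. \qed

\begin{Lemma}\label{four}
$BPGL(4)$ is Tate at $2$.
\end{Lemma}

\pf Index the coordinates of $\C^4$ by $H=(\Z/2)^2=\langle\sigma,\tau\rangle$. We first show that $BN$ is Tate, where $N=T\rtimes H\subset PGL(4)$.

The group $N$ acts linearly on $\P^3\times\P^3$, with the matrix entries $x_{h,h\sigma}$ and $x_{h,h\tau}$ as coordinates. Every coordinate stratum but the open one has a stabilizer of order at most $2$ in $H$, and is covered by Lemma \ref{monomial}. The open stratum gives the stack $[S/(H\times(\Gm)^2)]$, where $S=(\Gm)^8/T$. Take the products of the entries along the four $2$-cycles and the two oriented $4$-cycles of the square $H$. These identify $S$ with the torus
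\[ u_1u_2=y_1y_2z_1z_2 .\]
Here $\sigma$ exchanges the $z_i$, $\tau$ exchanges the $y_i$, and both exchange the $u_i$. The group $(\Gm)^2$ scales each of the three pairs.

Let $\bar S$ be the smooth variety given by the same equation, with $z_1z_2\neq0$ and $(u_1,u_2,y_1,y_2)\neq0$. The complement of $S$ in $\bar S$ consists of coordinate tori which $\tau$ does not preserve. By Lemma \ref{monomial} we may replace $S$ by $\bar S$. Put $u_{1,2}=u\pm u'$, $y_{1,2}=y\pm y'$ and
\[ Q=u^2-z_1z_2y^2,\qquad Q'=u'^2-z_1z_2y'^2 .\]
The equation becomes $Q=Q'$, and $\tau$ changes the sign of $(u',y')$. The fixed locus of $\tau$ is a torus, to which Lemma \ref{monomial} applies. The quotient of its complement by $\tau$ is the quotient of
\[ S'=\{Q=sQ',\ s\neq0,\ (u',y')\neq0,\ z_1z_2\neq0\} \]
by $\Gm$, acting on $(u',y',s)$ with weights $(1,1,-2)$. So we must consider $[S'/(\langle\sigma\rangle\times(\Gm)^3)]$.

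Let $O$ be a coordinate torus in the variables $u,y,u',y',z_1,z_2$. The subsets $\{Q=0\}$ and $\{Q'=0\}$ of $O$, and their intersection, are disjoint unions of translates of subtori. They give Tate stacks by Lemma \ref{monomial}, and hence so does $\{QQ'\neq0\}$. The part of $S'$ over $O$ is the union of $\{QQ'\ne0\}$ and a $\Gm$-torsor over $\{Q=Q'=0\}$. This shows that $BN$ is Tate.

Now let $G=(GL(2)\wr\Z/2)/\Gm$ be the stabilizer in $PGL(4)$ of an unordered decomposition $\C^4=V_1\oplus V_2$ into planes. Since $\chi(PGL(4)/G)=3$, it is enough to treat $G$. Let it act on the projective space of pairs $(X:V_1\ra V_2,\ Y:V_2\ra V_1)$. Let $U$ be the open set where $YX$ has distinct nonzero eigenvalues.

There are finitely many orbits outside $U$. The points $(1,0)$ and $(1,1)$ have stabilizers $PGL(2)\times\Gm$ and $PGL(2)\times(\Z/2)^2$. A point of any other of these orbits determines a line in each of $V_1$ and $V_2$, as a kernel, an image or a unique eigenline. So a Levi factor of its stabilizer has a diagonalizable subgroup of index at most $2$. All these orbits give Tate stacks.

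Diagonalizing $YX$ and $XY$ gives $[U/G]=[U_0/N]$. Here $U_0\subset\P^3$ consists of the pairs of invertible diagonal matrices with $YX$ not scalar. Its complement in $\P^3$ consists of the non-open coordinate strata and of one orbit with stabilizer $PO(2)\times(\Z/2)^2$. Since $H$ permutes the four coordinates freely, Lemma \ref{monomial} applies to all of these. As $BN$ is Tate, so is $[U_0/N]$. \qed

\begin{Lemma}\label{typeA}
$B(SL(n)/\mu_m)$ is Tate at $p$ if $p\nmid m$, or $p^2\nmid n$, or $p=2$ and $8\nmid n$.
\end{Lemma}

\pf By Lemma \ref{retract}(b) we may assume that $p\mid m$. Call a positive integer \emph{small} if its $p$-part is $1$, $p$ or $4$. We show that $BG$ is Tate for $G=(GL(n_1)\times\dots\times GL(n_k))/\mu_m$ whenever some $n_i$ is small. Here $\mu_m$ is embedded diagonally as scalars. This is enough, since $B(SL(n)/\mu_m)$ is a $\Gm$-torsor over $B(GL(n)/\mu_m)$. We use induction on $\sum n_i$.

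If $k\geq2$, apply the orbit rule to $\Hom(\C^{n_1},\C^{n_2})$. The stabilizer of a point of rank $r\geq1$ has Levi factor
\[ \Gm\times\big(GL(r)\times GL(n_1-r)\times GL(n_2-r)\times GL(n_3)\times\cdots\big)/\mu_m .\]
The sum of the sizes has dropped, and one of them is still small.

If $k=1$, let $d$ be the $p$-part of $n_1$. If $d<n_1$, then $p\nmid\binom{n_1}{d}$, and Lemma \ref{retract}(a) reduces us to the sizes $(d,n_1-d)$, which were just treated. So let $G=GL(d)/\mu_m$. If $d\mid m$, then $G\cong PGL(d)\times\Gm$, and Lemmas \ref{easy} and \ref{four} apply. Otherwise $d=4$, $m\equiv2\pmod 4$ and $G\cong SO(6)\cdot\Gm\subset GL(6)$. This group has two orbits on $\P^5$. Their stabilizers have Levi factors $SO(5)\times\Gm$ and $GL(2)^2/\mu_m$. \qed

\begin{Lemma}\label{excep}
$BG$ is Tate at $3$ for $F_4$, for the simply connected group $E_6$, and for both groups of type $E_7$. Also $BE_8$ is Tate at $5$.
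\end{Lemma}

\pf The groups $F_4$ (with $p=3$) and $E_8$ (with $p=5$) contain $(SL(p)\times SL(p))/\mu_p$, where $\mu_p$ is embedded by $\zeta\mapsto(\zeta^k,\zeta)$ with $p\nmid k$. The quotients have Euler characteristics $32$ and $48384$. Let $T$ be the diagonal torus of $SL(p)$ and $N=T\rtimes\Z/p$. By Lemma \ref{retract}(a), it is enough to treat $L=(SL(p)\times N)/\mu_p$.

Let $V$ be the standard representation of $SL(p)$. Let $W$ be the monomial representation of $N$ in which $t\in T$ acts as $t^k$. Then $L$ acts on $\Hom(W,V)$, and we stratify its projective space by rank. The open stratum is one orbit with stabilizer $\mu_p\times N/\mu_p$, which is covered by Lemma \ref{easy}.

For $0<r<p$, let $P\subset SL(p)$ be the stabilizer of an $r$-dimensional subspace $V_r$, and put $L_r=(P\times N)/\mu_p$. The stratum of rank $r$ gives the stack $[\Surj(W,V_r)/(L_r\times\Gm)]$. After a twist by a power of $\det V_r$, both $W$ and $V_r$ are representations of $L_r$. So we need only show that $BL_r$ is Tate. Since $\chi(P/T)=r!(p-r)!$, we may replace $L_r$ by $(T\times N)/\mu_p$. This group acts on the standard representation of $N$ twisted by a character of the first factor. It has finitely many orbits on the projective space, with diagonalizable stabilizers. This settles $F_4$ and $E_8$.

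Next let $G$ be $E_6$, $E_6\times\Gm$ or $(E_6\times\Gm)/\mu_3$, with $E_6$ simply connected. It has three orbits on the projective space of the $27$-dimensional representation. The open orbit has stabilizer the product of $F_4$ and a diagonalizable group. The other two stabilizers have at most two components, and Levi factors of types $B_4$ and $D_5$. Lemma \ref{retract} applies to these at $p=3$, so $BG$ is Tate. Finally, a group of type $E_7$ has one of these groups $G$ as a Levi subgroup, and the quotient has Euler characteristic $56$. \qed

\section{Odd Classes for Finite Groups}

Let $r>1$ be a power of $p$, and let $H=(\Z/r)^2$ with generators $\sigma,\tau$. Let $A$ be a finite $H$-module and $\Gamma=A\rtimes H$. Write $\bar H=H/pH$, and let $\Gamma_0$ be the kernel of $\Gamma\ra\bar H$. Let $Y$ be a product of projective spaces or complete flag varieties of representations of $\Gamma$, each of dimension at least $2$, whose sum is faithful. We call a subgroup of $\Gamma$ \emph{full} if it maps onto $\bar H$, and a point of $Y$ \emph{full} if its stabilizer is full.

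The proof of the next theorem fills free actions on tori by non-free actions on solid tori. This device is familiar from the study of group actions on $3$-manifolds; see \cite{Sam}.

\begin{Theorem}\label{odd}
Assume the following.
\begin{enumerate}
\item Some point of $Y$ has stabilizer $A$.
\item The set of full points is a disjoint union of invariant subsets $Y_0$ and $Y_1$, and no element of $\Gamma-\Gamma_0$ has fixed points in both.
\item There are $a,b\in A$ such that $a\sigma$ commutes with $b\tau$, and $\langle a^i\sigma,b^i\tau\rangle$ fixes a point of $Y_0$ for $i=0$ and a point of $Y_1$ for $i=1,2$.
\end{enumerate}
Then $\E_\nu^{odd}(B\Gamma)\neq0$ for every $\nu\geq 2$ with $\dim Y\leq p^\nu+1$. In particular $\Gamma$ is not even.
\end{Theorem}

\pf Put $d=\dim Y$ and $\E=\E_\nu$.

\smallskip
\noindent\emph{Step 1: a relation between tori.} A commuting pair in a group defines a map from the torus to its classifying space, and so a class in $H_2$. Let $\theta_i\in H_2(\Gamma;\Z)$ be the class of $(a^i\sigma,b^i\tau)$. We claim that $\theta_0-2\theta_1+\theta_2$ comes from $H_2(A)$.

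Let $\theta_{ij}\in H_2(A^2\rtimes H)$ be the class of $((a^i,a^j)\sigma,(b^i,b^j)\tau)$. Both projections to $\Gamma$ kill $\theta_{00}-\theta_{10}-\theta_{01}+\theta_{11}$. As the extensions split, the top two graded pieces of $H_2(A^2\rtimes H)$ in the Hochschild--Serre spectral sequence are $H_2(H)$ and $H_1(H,A)^2$. These are detected by the two projections. So our class comes from $H_2(A^2)$, and the multiplication $A^2\ra A$ gives the claim.

The group $H_2(A)=\Lambda^2A$ is generated by classes of pairs. Hence there is a finite list of commuting pairs whose classes add up to zero in $H_2(\Gamma)$. It consists of $(\sigma,\tau)$, two copies of $(b\tau,a\sigma)$, the pair $(a^2\sigma,b^2\tau)$, and some pairs in $A$. For each pair choose a fixed point in $Y$, as given by (3) or (1). Let $S\subset Y$ be the union of the orbits of these points, and put $S_0=S\cap Y_0$. Only the first pair has its point in $S_0$.

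The chosen points lift our tori to $Y_{h\Gamma}$. The lifted classes are torsion, since they come from the homology of finite stabilizers. The kernel of $H_2(Y_{h\Gamma})\ra H_2(\Gamma)$ is $H_2(Y)$, because all line bundles on $Y$ are equivariant. This kernel is torsion free. So the lifted classes add up to zero.

\smallskip
\noindent\emph{Step 2: a $3$-manifold.} Let $Z\subset A$ be the kernel of the action on $Y$, and put $G=\Gamma/Z$. The characters of $Z$ on the tautological line bundles generate $\widehat Z$, so the Chern classes of these bundles generate $\E^*(BZ)$. By the Leray--Hirsch theorem, $\E_\Gamma^*(Y)$ is free on even generators over $\E_G^*(Y)$. It is also free on even generators over $\E^*(B\Gamma)$. So it is enough to show that $\E_G^{odd}(Y)\neq0$.

Oriented bordism agrees with homology in degree $2$. By Step 1 there are a compact oriented $3$-manifold $W_0$ with a free $G$-action and an equivariant map $W_0\ra Y$, such that $\partial W_0/G$ is our union of tori. Each component of $\partial W_0$ is a torus $S^1\times S^1$ which maps to one point of $S$. Its stabilizer acts on it by translations, and this action extends to $D^2\times S^1$. Attach these solid tori equivariantly and extend the map by constants. We get a closed oriented $G$-manifold $W$ and an equivariant map $f:W\ra Y$.

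Rotation of the second circle gives an invariant nowhere zero vector field on the solid tori. It extends over $W_0/G$, since it is tangent to the boundary and each component of $W_0/G$ has Euler characteristic zero. So $TW$ is equivariantly the sum of a trivial line and an oriented plane bundle. Thus $W$ is equivariantly stably complex, and we have a class
\[ [W]=f_*(1)\in\E_G^{2d-3}(Y). \]
We will show that it is nonzero.

\smallskip
\noindent\emph{Step 3: a separating hypersurface.} By (2), the fixed set of a full subgroup lies in $Y_0$ or in $Y_1$. So $Y_0$ and $Y_1$ are closed. Let $\rho:Y'\ra Y/\Gamma_0$ be an $\bar H$-equivariant projective resolution of singularities. For an invariant subset $C\subset Y$, write $C'=\rho^{-1}(C/\Gamma_0)$.

Let $F$ be a connected component of the fixed locus of some $h\neq1$ in $Y'$. It is smooth, hence irreducible. Its image $\rho(F)$ is covered by the images of the finitely many closed sets $Y^\gamma$, with $\gamma\in\Gamma$ lifting $h$. So it lies in one of these images. By (2), $F$ cannot meet both $Y_0'$ and $Y_1'$.

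Let $C_0$ be the union of $Y_0'$ and of all such components $F$ which meet $Y_0'$. Let $C_1$ be the union of $Y_1'$, of the remaining components, and of $(S-S_0)'$. Two distinct components can meet only at points fixed by $\bar H$, and those lie in $Y_0'\cup Y_1'$. Also $\bar H$ acts freely above the points of $S$ with stabilizer $A$. It follows that the closed invariant sets $C_0$ and $C_1$ are disjoint. Moreover $\bar H$ acts freely outside $C_0\cup C_1$.

Choose an invariant smooth function $Y'\ra[0,1]$ equal to $i$ on $C_i$. Let $M$ be the level set of a regular value in $(0,1)$. Then $M/\bar H$ is a closed stably complex manifold of dimension $2d-1\leq2p^\nu+1$.

\smallskip
\noindent\emph{Step 4: the pairing.} Let $\omega\in H^2(\bar H;\F_p)$ be the product of the basis dual to $\sigma,\tau$. Let $\K_c$ be the connective cover of $\K$. It is an $MU$-module, with module maps to $\K$ and to $H\overline\F_p$. In its Atiyah--Hirzebruch spectral sequence, the first differential which can be nonzero has length $2p^\nu-1$. On $M/\bar H$, a differential from $H^2$ could therefore only hit the top degree. That is impossible, since $M/\bar H$ is $MU$-oriented. So $\omega$ lifts to $\K_c^2(M/\bar H)$. Pushing a lift forward along $M\subset Y'$ gives a class
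\[ \kappa'\in(\K_c)^3_{\bar H}(Y',C_0\cup C_1). \]
In ordinary cohomology it becomes $\pm\omega\cdot\delta(1_{C_0})$, where $\delta$ is the connecting map of the pair.

Let $\widetilde Y$ be a $G$-equivariant projective resolution of the graph of the rational map from $Y$ to $Y'$. Write $\pi:\widetilde Y\ra Y$ and $\pi':\widetilde Y\ra Y'$ for the projections, and put
\[ \kappa=\pi_*\pi'^*\kappa'\in(\K_c)_G^3(Y,S). \]
In the ordinary cohomology of the pair $(\widetilde Y,\pi^{-1}S)$, the class $\pi'^*\kappa'$ equals $\pm\pi^*(\omega\cdot\delta(1_{S_0}))$. Since $\pi$ is birational, $\kappa$ becomes $\pm\omega\cdot\delta(1_{S_0})$ in ordinary cohomology.

The map $f$ takes the solid tori into $S$. So $f^*\kappa$ lies in
\[ \K_c^3(W_0/G,\partial W_0/G)=H^3(W_0/G,\partial W_0/G;\overline\F_p). \]
Up to sign, its value $c$ on the fundamental class is the value of $\omega$ on the boundary tori which map to $S_0$. There is only one such torus, that of $(\sigma,\tau)$, and so $c=\pm1$. Thus $f^*\kappa$ is a linear combination of classes of free orbits in $W$, with coefficients adding up to $c$. Now pass to $\K$ and push forward to a point. We get
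\[ \int_Y\kappa\cdot[W]=\pm\int_Wf^*\kappa=\pm\,\mathrm{tr}_1^G(1)\in\K^0(BG). \]
This is nonzero by (\ref{tr}), so $[W]\neq0$. The last assertion follows from Lemma \ref{morava}(a). \qed

\section{Quotients of $SL(n)$}

We keep $H=(\Z/r)^2$. For $q$ dividing $r^2$, let $\mu_q^H$ be the group of functions $H\ra\mu_q$, and put
\[ \Gamma(r,q)=(\mu_q^H/\mu_q)\rtimes H\subset PGL(\C^H). \]

\begin{Lemma}\label{reduce}
Suppose that $r\mid m$ and $r^2\mid n$, and put $q=\gcd(m,r^2)$. If $SL(n)/\mu_m$ is even, then $\Gamma(r,q)$ is even.
\end{Lemma}

\pf By the Gysin sequence, multiplication by $c_1(\det)$ is onto on $MU^{odd}(B(GL(n)/\mu_m))$. This class is nilpotent on each skeleton, so $GL(n)/\mu_m$ is even.

Write $n=kr^2$. The subgroup $GL(r^2)^k/\mu_m$ is the centralizer of a block scalar matrix, whose $k$ eigenvalues are $p$-power roots of unity with no ratio in $\mu_m$. This subgroup retracts onto the diagonal $GL(r^2)/\mu_m$. In that group, consider the diagonal matrices given by the characters of $H$. Since $\mu_r\subset\mu_m$, their centralizer is
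\[ N=((\Gm)^H\rtimes H)/\mu_m .\]
By Lemma \ref{cent}, $N$ is even.

Choose $c$ with $q+cr^2\equiv0\pmod m$. Let $N$ act on $\C^H$, with $H$ permuting the coordinates and $t\in(\Gm)^H$ acting as $t^q\det(t)^c$. The orbits on $\P(\C^H)$ are represented by the characteristic functions of the nonempty subsets $I\subset H$. If $I\neq H$, the cocharacter which scales the coordinates outside $I$ is central in the stabilizer. It has weight $q$ on the normal space of the orbit. By Lemma \ref{AB}, the Gysin sequences of these orbits are short exact. So $MU_N^*(\P(\C^H))$ maps onto the equivariant cobordism of the open orbit. The stabilizer of the open orbit is therefore even. This stabilizer is
\[ ((\mu_q^H\cdot\Gm)\rtimes H)/\mu_m\cong\Gamma(r,q)\times\Gm . \]
\qed

\begin{Lemma}\label{big}
If $r\geq3$, then $\Gamma(r,r^2)$ is not even.
\end{Lemma}

\pf We apply Theorem \ref{odd} to the complete flag variety $Y$ of the regular representation. All stabilizers are abelian, and every abelian subgroup has a fixed point. Condition (1) holds for an $A$-fixed flag whose line is spanned by the sum of the elements of $A$.

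Let $B$ be a full abelian subgroup, so that $B$ maps onto $H$. Let $\alpha:B\times B\ra\C^*$ be the commutator pairing of lifts to $GL(\C^H)$. For $\gamma\in B$, the element $\gamma^r$ lies in $A$ and is fixed by $H$. So it is represented by a character $\chi$ of $H$, and $\alpha(\gamma,\gamma')^r=\chi(\gamma')^{\pm1}$. Hence $\alpha^r$ descends to an alternating form on $H$, and $\gamma^r=1$ exactly when $\gamma$ maps into its radical. If the radical contains an element outside $pH$, the form is trivial. So there are two types of $B$. Either $\alpha^r=1$ and $\gamma^r=1$ for all $\gamma\in B$, or $\alpha^r\neq1$ and $\gamma^r\neq1$ for all $\gamma\in B-\Gamma_0$. Let $Y_0$ and $Y_1$ consist of the points with stabilizers of the first and second type. Then (2) holds.

The elements $\tau(a)^{-1}a\cdot\sigma(b)b^{-1}$, with $a,b\in\mu_{r^2}^H$, are exactly the functions with product $1$. One such function is the constant $\zeta$, where $\zeta$ is a primitive root of unity of order $r^2$. So we can choose $a,b$ such that the commutator of $a^i\sigma$ and $b^i\tau$ in $GL(\C^H)$ is $\zeta^i$. As $r\geq3$, both $\zeta^r$ and $\zeta^{2r}$ differ from $1$. This gives (3). \qed

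\begin{Lemma}\label{small}
If $p$ is odd, then $\Gamma(p,p)$ is not even.
\end{Lemma}

\pf The dual of the $H$-module $\mu_p^H/\mu_p$ is the module $A\subset\mu_p^H$ of functions with product $1$. By Lemma \ref{morava}, it is enough to show that $\E_2^{odd}(B\Gamma)\neq0$ for $\Gamma=A\rtimes H$. We apply Theorem \ref{odd} with $\nu=2$ and $Y=\P(\C^H)$, which has dimension $p^2-1$. A coordinate point has stabilizer $A$.

Let $z=(z_h)$ be a full point. Then $(z_h^p)$ is an eigenvector of $H$. So we can scale $z$ to make $z_h^p=\chi(h)$ for a character $\chi$. Put
\[ g(z)=\prod_{h\in H}z_h\in\mu_p .\]
Rescaling by a root of unity of order dividing $p^2$ does not change this product. So $g$ is well defined and $\Gamma$-invariant.

Suppose that an element of $\Gamma$ with image $c\neq1$ in $H$ fixes two full points $z$ and $z'$, scaled as above. Then $u_h=z'_h/z_h$ satisfies $u_{hc}=\lambda u_h$ for some $\lambda\in\mu_p$, and $u_h^p=\psi(h)$ for a character $\psi$. Let $C$ be a complement of $\langle c\rangle$ in $H$. Since $p$ is odd,
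\[ g(z')/g(z)=\prod_{h\in C}u_h^p\,\lambda^{p(p-1)/2}=\prod_{h\in C}\psi(h)=1 .\]
So (2) holds with $Y_0=\{g=1\}$ and $Y_1=\{g\neq1\}$.

Let $t=(\zeta,1,\dots,1)\in\mu_p^H$ with $\zeta\neq1$. Define $a,b\in A$ by $t\sigma t^{-1}=a\sigma$ and $t\tau t^{-1}=b\tau$. The group $\langle a^i\sigma,b^i\tau\rangle=t^iHt^{-i}$ fixes the point $(\zeta^i,1,\dots,1)$, at which $g=\zeta^i$. This gives (3). \qed

\begin{Theorem}\label{negA}
The group $SL(n)/\mu_m$ is not even at an odd prime $p$ if $p\mid m$ and $p^2\mid n$. It is not even at $2$ if $16\mid m$.
\end{Theorem}

\pf Apply Lemma \ref{reduce} with $r=p$ in the first case and $r=4$ in the second. Then $q=r^2$, or $q=r=p$ is odd. Now use Lemmas \ref{big} and \ref{small}. \qed

\begin{Theorem}\label{pgl}
Let $G=PGL(n)$ and $R=\Z$. If $n$ is squarefree or twice a squarefree number, then (A), (B) and (C) hold. If a square greater than $4$ divides $n$, then all three fail. These two cases include every $n\not\equiv8\pmod{16}$.
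\end{Theorem}

\pf In the first case $BG$ is Tate at every prime by Lemma \ref{typeA}, and Theorem \ref{compare} applies. In the second case $n$ is divisible by $16$ or by the square of an odd prime, and Theorem \ref{negA} applies. \qed

\section{The Exceptional Groups}

In the next two lemmas $p=3$.

\begin{Lemma}\label{e8}
The group $E_8$ is not even.
\end{Lemma}

\pf It has an element of order $3$ with centralizer $SL(9)/\mu_3$. Apply Lemma \ref{cent} and Theorem \ref{negA}. \qed

\begin{Lemma}\label{e6}
The adjoint group $E_6^{ad}$ is not even.
\end{Lemma}

\pf We use the standard $\Z/3$-grading
\[ \mathfrak e_6=\mathfrak{sl}_3^{\oplus3}\oplus U\oplus U^*,\qquad U=\C^3\otimes\C^3\otimes\C^3 .\]
Let $L\subset E_6^{ad}$ be the centralizer of the element of order $3$ which defines it. The group $L$ acts faithfully on $U$, and its identity component is the image of $SL(3)^3$. The cyclic permutation $c$ of the tensor factors is an automorphism of $\mathfrak e_6$ of order $3$, so it lies in $L$. Since $\pi_1(E_6^{ad})=\Z/3$, the group $L$ has at most three components. So $L=L^0\rtimes\langle c\rangle$.

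Let $J\subset SL(3)$ be the Heisenberg group of order $27$ and exponent $3$. Let $S\cong\F_3^2$ be the subgroup of $L$ formed by the elements $h\otimes h\otimes h$, $h\in J$. By Lemma \ref{cent}, it is enough to show that the centralizer $P$ of $S$ in $L$ is not even.

The subgroup $J/\mu_3$ of $PGL(3)$ is its own centralizer. So $P$ consists of the elements $(g_1\otimes g_2\otimes g_3)c^i$ with $g_j\in J$ and $g_1g_2g_3$ scalar. The elements $\zeta(1\otimes h\otimes h^{-1})$, with $\zeta\in\mu_3$ and $h\in J$, form a subgroup $J'\cong J$. The commutator of such an element with $c$ is $(h\otimes h\otimes h)^{\pm1}$. Hence $P=(S\times\langle c\rangle)\rtimes J'$, a group of order $3^6$.

Let $\Gamma$ be the group obtained by replacing the $J'$-module $S\times\langle c\rangle$ by its dual. It has order $3^6$. It is generated by elements $x_1,x_2\in J'$ and characters $\xi_1,\xi_2$, all of order $3$, and its centre is $\langle z,w\rangle\cong\F_3^2$, where
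\[ [x_1,x_2]=z,\qquad [x_i,\xi_j]=w^{\delta_{ij}},\qquad [\xi_1,\xi_2]=1 .\]
By Lemma \ref{morava}, it is enough to show that $\E_2^{odd}(B\Gamma)\neq0$.

Write $\Gamma=A\rtimes H$, with $A=\langle x_2,\xi_1,z,w\rangle$, $\sigma=x_1$ and $\tau=\xi_2$. Let $V_1$ be a faithful $3$-dimensional representation of the quotient $J'$. Let $V_2$ be a faithful $9$-dimensional representation of the extraspecial group $\Gamma/\langle z\rangle$. Take $Y=\P(V_1)\times\P(V_2)$, which has dimension $10=3^2+1$. The commutator subgroup $\langle z,w\rangle$ acts faithfully on the sum of the two lines at any point. So all stabilizers are abelian. Since $A$ is a maximal abelian subgroup, condition (1) of Theorem \ref{odd} holds.

The relations show that, modulo the centre, a full abelian subgroup is generated by
\[ x_1x_2^s\xi_1^t\quad\text{and}\quad\xi_2\xi_1^{-s} \]
for some $s,t\in\F_3$. Any of its elements outside $A$ determines $s$. Indeed, $s$ is the ratio of the exponents of $x_2$ and $x_1$ if the latter is nonzero. Otherwise $-s$ is the ratio of the exponents of $\xi_1$ and $\xi_2$. So (2) holds with $Y_0=\{s=0\}$ and $Y_1=\{s\neq0\}$. Condition (3) holds with $a=x_2$ and $b=\xi_1^{-1}$. Theorem \ref{odd} now applies with $\nu=2$. \qed

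\begin{Theorem}\label{main}
Let $G$ be a simple algebraic group over $\C$, of any isogeny type. Let $p$ be an odd prime and $R=\Z_{(p)}$. If $(G,p)$ is not in the list (\ref{list}), then
\[ \Om(BG;R)\cong MU^*(BG;R)\quad\text{and}\quad CH^*(BG)\otimes R\cong MU^*(BG;R)\,\widehat\otimes_{MU^*}\Z . \]
If $(G,p)$ is in the list, then $MU^{odd}(BG;R)\neq0$ and neither map is onto. In particular (A), (B) and (C) are equivalent for $G$.
\end{Theorem}

\pf An odd prime $p$ is a torsion prime of a simple group only for $SL(n)/\mu_m$ with $p\mid m$, for the types $F_4$, $E_6$, $E_7$, $E_8$ with $p=3$, and for $E_8$ with $p=5$ \cite{Dem}. So outside the list, $BG$ is Tate by Lemmas \ref{retract}(b), \ref{typeA} and \ref{excep}. Theorem \ref{compare} then gives (A), and hence (B). In the listed cases (C) fails, by Theorem \ref{negA} and Lemmas \ref{e8} and \ref{e6}. The targets of both maps then have nonzero elements of odd degree. \qed

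\begin{Remark}
Products of Tate stacks are Tate, and a direct factor of an even group is even. So at an odd prime the three conditions are also equivalent for any product of simple groups, and they hold exactly when no factor is in the list (\ref{list}). This covers all adjoint and all simply connected semisimple groups.
\end{Remark}

\end{document}
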